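\documentclass[12pt, draftclsnofoot, onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\pe}{p_{\rm e}}

\title{The Scaling Exponent of Successive Cancellation List Decoding of Polar Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent This work determines how fast polar codes approach capacity under successive cancellation list (SCL) decoding, a problem left open by Mondelli, Hassani, and Urbanke. For every binary memoryless symmetric channel, block length $N$, and list size $L\le 2^{\sqrt N-1}$, the smallest gap to capacity over all frozen sets and all precoders is found up to a factor $O(\log^4N)$. If the channel has scaling exponent $\mu$ under successive cancellation decoding, this gap is $N^{-1/\mu+o(1)}(\log 2L)^{2/\mu-1}$. Hence, a list of size $2^{N^{o(1)}}$ leaves the scaling exponent unchanged, whichever linear code is used, whereas a list of size $2^{N^\beta}$, $0<\beta<1/2$, lowers it to $\mu/(1+\beta(\mu-2))$. Polarization-adjusted convolutional codes attain this value. Precoding is needed for the gain: at small error probabilities, the original polar codes keep the exponent $\mu$ even under optimal decoding.
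\end{abstract}

\section{Introduction}\label{sec:intro}

Under successive cancellation (SC) decoding, polar codes reach the capacity $I(W)$ of every binary memoryless symmetric (BMS) channel $W$ in time $O(N\log N)$, where $N$ is the block length \cite{Ari09}. Their main weakness is slow convergence. At a fixed error probability, the gap between capacity and rate behaves like $N^{-1/\mu}$, and the \emph{scaling exponent} $\mu$ is at least $3.579$ \cite{HAU14} and at most $4.714$ \cite{MHU16}. The upper bound was later lowered to $4.63$ \cite{WLVG23}. The best codes have exponent $2$ \cite{PPV10}, and this value can be approached by replacing Ar\i kan's transform with large kernels \cite{FHMV21,GRY22}.

In practice the transform is kept and the decoder is changed. The SC list (SCL) decoder of Tal and Vardy \cite{TV15} follows $L$ candidate paths at once. It is usually combined with a precoder, such as a cyclic redundancy check (CRC), dynamic frozen bits \cite{TM16}, or the convolution of polarization-adjusted convolutional (PAC) codes \cite{Ari19}. At short lengths such schemes come close to the finite-length limits. It is therefore natural to ask whether they have a better scaling exponent.

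Mondelli, Hassani, and Urbanke \cite{MHU15} studied this question. They proved that a list of fixed size does not change the exponent of maximum a posteriori (MAP) decoding, and that a fixed number of corrections by a genie does not change the exponent of SC decoding over the binary erasure channel (BEC). Neither statement covers the SCL decoder, and they posed its scaling exponent as an open problem. Later work bounded the list size that suffices for MAP performance \cite{FVY21}, and related the required list size to the conditional entropy of the decoded prefix \cite{CP22}. Polar codes concatenated with short outer codes were analyzed through the dispersion of the synthetic channels in \cite{GB19}. To the best of our knowledge, the exponent of SCL decoding has remained unknown, even for a constant list size on the BEC.

This paper solves the problem for all BMS channels, all precoders, and all list sizes up to $2^{\sqrt N-1}$. The main result gives the smallest gap to capacity up to a factor $O(\log^4N)$. In terms of the scaling exponent, the gap is
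\begin{equation}\label{eq:law}
N^{-1/\mu+o(1)}\,(\log 2L)^{2/\mu-1}.
\end{equation}
In particular, a polynomial list improves on SC decoding by at most a polylogarithmic factor. The lower bound holds for every binary linear code, for every path metric that does not use future frozen values, and for stack decoding. The upper bound is attained by PAC codes with the decoder of \cite{TV15}.

The method comes from the latency analysis of simplified SC decoding by Mondelli, Hashemi, Cioffi, and Goldsmith \cite{MHCG21}. There, the decoding tree is cut at an intermediate depth, the nodes that are already polarized are pruned as Rate-0 or Rate-1 nodes, and only the remaining nodes are charged. We apply this accounting to rate instead of time. The information carried by an un-polarized node with $M$ leaves fluctuates by about $\sqrt M$ bits, and a list can absorb about $\log L$ bits. The tree should thus be cut where $M\approx(\log L)^2$. We show that each un-polarized node at that depth costs about $\log L$ frozen bits, and that no choice of code avoids this cost. Three further ingredients come from earlier work. The converse tracks a pointwise version of the entropy used in \cite{CP22}. The observation that bursts of noise force a large search goes back to \cite{JB67}. The achievability proof counts wrong paths by their first error, as is classical for tree codes \cite{Gal68}.

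Section~\ref{sec:prel} defines the codes, the decoders, and the scaling exponent. Section~\ref{sec:main} states and proves the main theorem, using two lemmas whose proofs are in Appendix~\ref{app:proofs}. Section~\ref{sec:exp} derives \eqref{eq:law} and treats codes without precoding. Section~\ref{sec:concl} lists what remains open.

\section{Polar Coding Preliminaries}\label{sec:prel}

\subsection{Channel Polarization}

Throughout, $W$ is a BMS channel with $0<I(W)<1$, $N=2^n$, and logarithms are in base $2$. The symbols $c$ and $C$ denote positive constants that may change from line to line. They depend at most on $W$ and on the target error probability $\pe$.

Let $V$ be a BMS channel with uniform input $X$ and output $Y$, and let $p=\PP(X=0\mid Y)$. Its Bhattacharyya parameter is $Z(V)=\EE[2\sqrt{p(1-p)}]$. Define
\[
H(V)=1-I(V),\qquad \rho(V)=\min\{Z(V),1-Z(V)\},\qquad \imath_V=-\log P(X\mid Y).
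\]
The random variable $\imath_V$ has mean $H(V)$, and $\sigma(V)$ denotes its standard deviation. One polarization step turns two copies of $V$ into channels $V^0$ and $V^1$. We use the following standard relations \cite{Ari09,RU08}, where $Z=Z(V)$:
\begin{gather}
Z^2\le H(V)\le Z,\qquad H(V^0)+H(V^1)=2H(V),\label{eq:HZ}\\
Z\sqrt{2-Z^2}\le Z(V^0)\le 2Z-Z^2,\qquad Z(V^1)=Z^2.\label{eq:Z}
\end{gather}

A word $v\in\{0,1\}^m$ is a \emph{node} at depth $m$ of the decoding tree, and $W_v$ is the channel obtained from $W$ by the corresponding $m$ steps. The leaves below $v$ form the interval $J_v$ of those $i\in\{1,\dots,N\}$ for which the $n$-bit expansion of $i-1$ starts with $v$. We write $Z_i$ and $h_i$ for the values of $Z$ and $H$ at leaf $i$.

Let $U$ be uniform on $\{0,1\}^N$, let $G_N$ be Ar\i kan's transform, and let $Y$ be the output of $N$ uses of $W$ on input $UG_N$. Write $U^i=(U_1,\dots,U_i)$ and
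\[
\imath_i=-\log P(U_i\mid Y,U^{i-1}),\qquad \imath(J)=\sum_{i\in J}\imath_i,\qquad h(J)=\sum_{i\in J}h_i=\EE\,\imath(J).
\]
By the recursive structure of $G_N$ \cite{Ari09}, a one-to-one image of the bits indexed by $J_v$ is sent over $|J_v|$ independent copies of $W_v$, whose outputs are equivalent to $Y$ together with all earlier bits. Consequently,
\begin{equation}\label{eq:iid}
\imath(J_v)\text{ is distributed as a sum of $|J_v|$ independent copies of }\imath_{W_v}.
\end{equation}
The amount of un-polarized channels at depth $m$ is measured by
\begin{equation}
\Phi(m)=\sum_{v\in\{0,1\}^m}H(W_v)\bigl(1-H(W_v)\bigr).
\end{equation}

\subsection{Construction}

\begin{definition}[Precoded polar code]
A precoded polar code consists of a frozen set $F\subseteq\{1,\dots,N\}$ and a Boolean function $g_i$ for each $i\in F$. The \emph{frozen values} $S_i$, $i\in F$, are independent uniform bits known to both ends. The encoder puts the message in the positions outside $F$, sets $U_i=S_i\oplus g_i(U^{i-1})$ for $i\in F$, and sends $UG_N$. The rate is $R=1-|F|/N$.
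\end{definition}

For a uniform message, $U$ is uniform on $\{0,1\}^N$. Write $S^i=(S_j:j\in F,\ j\le i)$ and $f(J)=|F\cap J|$. A prefix $u^i$ is \emph{valid} if it satisfies the constraints at all frozen positions up to $i$. Note that
\begin{equation}\label{eq:gap}
N\bigl(I(W)-R\bigr)=|F|-NH(W).
\end{equation}

By Gaussian elimination, every binary linear code of length $N$ arises with linear $g_i$ and $S^N=0$ \cite{TM16}. PAC codes are the case $g_i(u^{i-1})=\bigoplus_{l=1}^{i-1}\gamma_lu_{i-l}$ for a binary sequence $\gamma$. An \emph{Ar\i kan code} has $g_i=0$ and freezes the $|F|$ positions with the largest $Z_i$.

\subsection{Successive Cancellation List Decoding}

At step $i$, the SCL decoder extends each stored prefix in all valid ways and keeps the $L$ extensions with the largest $P(u^i\mid Y)$, breaking ties at random. After step $N$ it outputs the most likely survivor. The converse applies to a wider class.

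\begin{definition}[Causal list decoder]\label{def:causal}
A decoder with input $(Y,S^N)$ is \emph{causal with list size $L$} if there are sets $\mathcal L_i\subseteq\{0,1\}^i$, $1\le i\le N$, of size at most $L$, such that:
\begin{enumerate}
\item $\mathcal L_i$ is a function of $Y$, $S^i$, and the decoder's own randomness;
\item whenever the decoder is correct, $U^i\in\mathcal L_i$ for all $i$.
\end{enumerate}
\end{definition}

The SCL decoder is causal. It stays causal with approximate path metrics, or when a CRC is checked only at the end. The stack decoder \cite{NC12}, limited to $L$ removals from its stack, is causal too. Indeed, the order in which it removes prefixes of length at most $i$ does not depend on the longer prefixes in the stack. One can therefore take for $\mathcal L_i$ the first $L$ prefixes of length $i$ that it removes when run on the tree truncated at length $i$.

Random frozen values are only a convenience. Suppose that the $g_i$ are linear. Adding a fixed vector $w$ to $U$, and applying the symmetry of $W$ to the outputs in the support of $wG_N$, translates all paths by $w$ and preserves their likelihoods. Hence the error probability of the SCL decoder, and that of the MAP decoder, is the same for every value of $S^N$, including $S^N=0$.

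\subsection{Scaling Exponent}

\begin{definition}[Gap and scaling exponent]
Fix $\pe\in(0,1)$. Let $\Delta_L(N)$ be the smallest value of $I(W)-R$ over all precoded polar codes of length $N$ that have a causal decoder with list size $L$ and block error probability at most $\pe$. The channel $W$ \emph{has scaling exponent $\mu$} if $\Delta_1(N)=N^{-1/\mu+o(1)}$.
\end{definition}

Remark~\ref{rmk:def} shows that this agrees with the usual definition through Ar\i kan codes. The main theorem does not assume that the exponent exists.

\section{Gap to Capacity under List Decoding}\label{sec:main}

\begin{theorem}[Gap to capacity with list size $L$]\label{th:main}
Let $W$ be a BMS channel with $0<I(W)<1$ and let $\pe\in(0,1)$. For a list size $L\ge1$, set
\[
K=\log(2L),\qquad m=n-\lceil 2\log K\rceil .
\]
There are constants $c,C,n_0$, depending only on $W$ and $\pe$, such that for $n\ge n_0$ and $K\le\sqrt N$,
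\begin{equation}\label{eq:main}
c\,K\Phi(m)-C\sqrt N\;\le\;N\Delta_L(N)\;\le\;C\,n^4K\Phi(m).
\end{equation}
If $\pe<1/2$, the term $C\sqrt N$ can be dropped. The upper bound is attained, with error probability $O(1/N)$, by a PAC code under SCL decoding with list size $L$.
\end{theorem}

Two lemmas are needed. The converse charges nodes that are far from polarized, whereas the construction pays for all nodes that are not extremely polarized. The first lemma shows that both counts are governed by $\Phi$.

\begin{lemma}[Number of un-polarized nodes]\label{lem:count}
There are constants $\delta,c,C>0$, depending only on $W$, such that for every depth $d\ge0$:
\begin{enumerate}
\item at least $c\,\Phi(d)$ nodes at depth $d$ satisfy $\rho(W_v)\ge\delta$;
\item $\sum_{v\in\{0,1\}^d}\bigl(\log(1/\rho(W_v))\bigr)^{-2}\le C\,\Phi(d)$, so for every $x\ge1$ at most $Cx^2\Phi(d)$ nodes at depth $d$ satisfy $\rho(W_v)\ge2^{-x}$;
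\item $\Phi(d+1)\le2\Phi(d)$ and $\Phi(d)\ge c$.
\end{enumerate}
\end{lemma}

The second lemma bounds the fluctuations of $\imath$ from both sides.

\begin{lemma}[Fluctuations below a node]\label{lemma:fluct}
\leavevmode
\begin{enumerate}
\item For every $\delta>0$ there is $C_\delta$ with the following property. If $\rho(W_v)\ge\delta$, then $\imath(J_v)$ lies in any fixed real interval of length $\ell$ with probability at most $C_\delta(\ell+1)/\sqrt{|J_v|}$.
\item There is an absolute constant $C_1\ge1$ such that, with probability at least $1-2/N$, every interval $J$ of positions satisfies
\[
\imath(J)\le h(J)+C_1\bigl(\sqrt{|J|\,n}+n^2\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We prove the lower bound first. We then prove the upper bound, separately for small and for large lists.

\emph{Lower bound.} Fix a code and a causal decoder with list size $L$. Let $\mathcal S$ be the event of correct decoding, so that $\PP(\mathcal S)\ge1-\pe$. Define
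\[
D_i=-\log P(U^i\mid Y,S^i)\ge0,\qquad
\omega_i=\begin{cases}1+\log P(S_i\mid Y,S^{i-1}),& i\in F,\\ 0,& i\notin F,\end{cases}
\]
with $D_0=0$, and let $\omega(J)=\sum_{i\in J}\omega_i$. Here $D_i$ is the remaining uncertainty about the true prefix, and $\omega_i$ is the part of a frozen bit that is wasted because it was predictable. As $S^i$ is a function of $U^i$, we have $P(U^i\mid Y)=P(S^i\mid Y)P(U^i\mid Y,S^i)$. Taking logarithms and differences gives, for every interval $J=(a,b]$,
\begin{equation}\label{eq:balance}
f(J)-\imath(J)=\omega(J)-D_b+D_a .
\end{equation}

For $i\in F$, the variable $S_i$ takes at most two values, so $\EE[2^{-\omega_i}\mid Y,S^{i-1}]\le1$. Thus $\EE\,2^{-\omega(J)}\le1$ for every fixed set $J$. By Markov's inequality and integration, for $t\ge0$,
\begin{equation}\label{eq:omega}
\PP(\omega(J)<-t)\le2^{-t},\qquad \EE\max\{-\omega(J),0\}\le2 .
\end{equation}
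Given $(Y,S^i)$ and the decoder's randomness, the entries of $\mathcal L_i$ with posterior probability below $2^{-K-t}$ have total posterior probability at most $2^{-t}$. The same reasoning applies to the single output word. Therefore,
\begin{equation}\label{eq:D}
\PP(\mathcal S,\ D_i>K+t)\le2^{-t},\qquad \PP(\mathcal S,\ D_N>t)\le2^{-t}.
\end{equation}

Let $\theta=(1-\pe)/10$, and fix a constant $t\ge4/\theta$ with $2^{-t}\le\theta/6$. Take $\delta$ from Lemma~\ref{lem:count}. As $K\ge1$, there is an integer constant $r\ge0$ such that
\[
C_\delta\,\frac{4(K+t)+1}{2^{r/2}K}\le\frac\theta2 .
\]
If $m\ge r$, let $\mathcal U$ be the set of nodes at depth $m-r$ with $\rho(W_v)\ge\delta$. Each of them has at least $2^rK^2$ leaves, and Lemma~\ref{lem:count} gives $|\mathcal U|\ge c\,\Phi(m-r)\ge c\,2^{-r}\Phi(m)$. If $m<r$, let $\mathcal U$ be empty, and note that $K\Phi(m)\le2^r\sqrt N$.

Take $v\in\mathcal U$ and write $J_v=(a,b]$. If $-t\le\omega(J_v)\le K+t$ and $D_a,D_b\le K+t$, then \eqref{eq:balance} places $\imath(J_v)$ within $2(K+t)$ of the constant $f(J_v)$. By Lemma~\ref{lemma:fluct} and the choice of $r$, this has probability at most $\theta/2$. Together with \eqref{eq:omega} and \eqref{eq:D}, this yields
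\begin{equation}\label{eq:pernode}
\PP\bigl(\mathcal S,\ \omega(J_v)\le K+t\bigr)\le3\cdot2^{-t}+\theta/2\le\theta .
\end{equation}
In words, a successful decoder almost always wastes more than $K$ frozen bits at $v$.

Let $J^*$ be the set of positions that are not below any node of $\mathcal U$. Consider the following events:
\begin{enumerate}
\item $\mathcal S$ occurs, and $\omega(J_v)\le K+t$ for more than half of the nodes $v\in\mathcal U$;
\item $\sum_{v\in\mathcal U}\max\{-\omega(J_v),0\}>2|\mathcal U|/\theta$;
\item $\omega(J^*)<-t$;
\item $\mathcal S$ occurs and $D_N>t$;
\item $\imath((0,N])<NH(W)-\sigma(W)\sqrt{N/\theta}$.
\end{enumerate}
The first has probability at most $2\theta$, by \eqref{eq:pernode} and Markov's inequality. Each of the others has probability at most $\theta$. For the second and third this follows from \eqref{eq:omega}, for the fourth from \eqref{eq:D}, and for the fifth from \eqref{eq:iid} at the root and Chebyshev's inequality. No independence between nodes is used.

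Since $6\theta<\PP(\mathcal S)$, some outcome in $\mathcal S$ avoids all five events. For that outcome, \eqref{eq:balance} with $J=(0,N]$ gives
\begin{align*}
|F|&=\imath((0,N])+\sum_{v\in\mathcal U}\omega(J_v)+\omega(J^*)-D_N\\
&\ge NH(W)-\sigma(W)\sqrt{N/\theta}+\frac{|\mathcal U|}2(K+t)-\frac{2|\mathcal U|}\theta-2t\\
&\ge NH(W)+\frac{K|\mathcal U|}2-C\sqrt N .
\end{align*}
By \eqref{eq:gap}, this is the lower bound in \eqref{eq:main}.

Now let $\pe<1/2$. By \eqref{eq:balance}--\eqref{eq:D}, the inequality $\imath((0,N])\le|F|+2t'$ holds with probability at least $1-\pe-2^{1-t'}$. This exceeds $1/2$ for a large constant $t'$. Since $\sigma(W)>0$ (see \eqref{eq:sigma} below), the central limit theorem gives $|F|-NH(W)\ge c\sqrt N$ for large $n$. A convex combination of the two lower bounds removes the term $C\sqrt N$.

\emph{Upper bound for small lists.} Call a node \emph{Rate-1} if $Z(W_v)\le N^{-3}$, \emph{Rate-0} if $Z(W_v)\ge1-N^{-3}$, and \emph{un-polarized} otherwise. By \eqref{eq:HZ}, a Rate-1 node has $H(W_v)\le N^{-3}$ and a Rate-0 node has $H(W_v)\ge1-2N^{-3}$. By Lemma~\ref{lem:count}, at most $Cn^2\Phi(d)$ nodes at depth $d$ are un-polarized.

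Take the Ar\i kan code that freezes every leaf that is not Rate-1. It is the PAC code with $\gamma=0$, and
\begin{equation}\label{eq:sc}
|F|-NH(W)\le\sum_{i\in F}(1-h_i)\le Cn^2\Phi(n).
\end{equation}
Its error probability under SC decoding is at most $\sum_{i\notin F}Z_i\le N^{-2}$ \cite{Ari09}. So $U^i$ can be estimated from $(Y,S^i)$ with error probability at most $N^{-2}$, which implies that $P(U^i\mid Y,S^i)\le1/2$ with probability at most $2N^{-2}$. Hence, with probability at least $1-2/N$, the true prefix is the unique most likely valid prefix at every step. The SCL decoder is then correct for every list size.

Let $C_2$ be an absolute constant such that $C_1n^2+6n+4\le C_2n^2/2$ for all $n\ge1$. If $K\le C_2n^2$, then
\[
\Phi(n)\le2^{n-m}\Phi(m)\le2K^2\Phi(m)\le2C_2n^2K\Phi(m),
\]
and \eqref{eq:sc} proves the upper bound.

\emph{Upper bound for large lists.} Let $K>C_2n^2$. Let $M$ be the largest power of two with $M\le K^2/(16C_1^2n)$, which exists for large $n$. Set
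\[
d=n-\log M,\qquad T=\bigl\lceil C_1(\sqrt{Mn}+n^2)\bigr\rceil .
\]
Then
\begin{equation}\label{eq:param}
T+6n+2\le K-1=\log L,\qquad 1\le2^{d-m}\le Cn .
\end{equation}
The frozen set is built in two stages. The first stage treats each node $v$ at depth $d$ separately.
\begin{itemize}
\item If $v$ is Rate-1, freeze nothing. If $v$ is Rate-0, freeze all of $J_v$.
\item If $v$ is un-polarized, write $J_v=(a,b]$ and freeze $i\in J_v$ whenever $\lceil h((a,i])\rceil>\lceil h((a,i-1])\rceil$. Then freeze also the last $T+1$ positions of $J_v$ that are still free, or all of them if there are fewer.
\end{itemize}
The second stage freezes the last $6n+1$ free positions of the whole block, or all of them if there are fewer. An un-polarized node receives at most $h(J_v)+T+2$ frozen positions in the first stage. Therefore, by Lemma~\ref{lem:count} and \eqref{eq:param},
\[
|F|-NH(W)\le(T+2)\,Cn^2\Phi(d)+6n+2\le Cn^3K\Phi(m).
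\]

It remains to bound the error probability. Call a node at depth $d$ \emph{empty} if the first stage freezes all its positions, and \emph{mixed} if it is un-polarized and not empty. Let $\mathcal G$ be the event that the following three statements hold:
\begin{enumerate}
\item every interval $J$ with $|J|\le M$ has $\imath(J)\le h(J)+T$;
\item the sum of $\imath_i$ over all positions below Rate-1 nodes at depth $d$ is at most $1$;
\item for every interval $J$, the sum of $\imath_i-1$ over the positions of $J$ below empty nodes is at most $3n$.
\end{enumerate}
The first fails with probability at most $2/N$, by Lemma~\ref{lemma:fluct}. The sum in the second has nonnegative terms and mean at most $N^{-2}$. For the third, $\EE[2^{\imath_i-1}\mid Y,U^{i-1}]\le1$, so each of the at most $N^2$ intervals fails with probability at most $N^{-3}$. Thus $\PP(\mathcal G)\ge1-4/N$.

Assume $\mathcal G$, and consider the excess $e(J)=\imath(J)-f(J)$, at first for the frozen set of the first stage. Since $0\le h_i\le1$, the rounding rule freezes at least $h(J)-1$ positions of any interval $J$ inside a mixed node. Hence $e(J)\le T+1$ for such an interval. If, in addition, $J$ ends at the last position of the node and contains a free position, then it contains all $T+1$ additional frozen positions, and $e(J)\le0$.

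Now let $a$ be a position that is still free after the second stage, and let $j\ge a$. Split $[a,j]$ along the nodes at depth $d$. The empty nodes contribute at most $3n$ to the excess, and the Rate-1 nodes contribute at most $1$. Each mixed node contributes at most $0$, except possibly the one containing $j$, and there is no exception if $j=N$. The second stage does not increase any excess, and it lowers that of $[a,N]$ by $6n+1$. For the final frozen set we obtain
\begin{equation}\label{eq:excess}
e([a,j])\le T+3n+2,\qquad e([a,N])\le-3n .
\end{equation}

Choose the convolution $\gamma_1,\gamma_2,\dots$ uniformly at random. The pair $(U,Y)$ is independent of $\gamma$, and $\mathcal G$ depends only on $(U,Y)$. Fix $(U,Y)\in\mathcal G$. A \emph{rival} at step $j$ is a valid prefix $u^j\ne U^j$ with $P(u^j\mid Y)\ge P(U^j\mid Y)$.

Consider the prefixes that satisfy this inequality and first differ from $U^j$ at position $a$. Given $(Y,U^{a-1})$, each has conditional probability at least $2^{-\imath([a,j])}$. So there are at most $2^{\imath([a,j])}$ of them. Such a prefix is not valid if $a\in F$. If $a\notin F$, put $w=u^j\oplus U^j$. Validity then requires
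\[
w_i\oplus\bigoplus_{l=1}^{i-a}\gamma_lw_{i-l}=0\qquad\text{for all }i\in F\cap(a,j].
\]
The equation for $i$ contains $\gamma_{i-a}$ with coefficient $w_a=1$, and no $\gamma_l$ of larger index. So all the equations hold with probability $2^{-f([a,j])}$.

The expected number of rivals at step $j$ is therefore at most $\sum_{a\notin F,\,a\le j}2^{e([a,j])}$. By \eqref{eq:excess}, this is at most $N2^{T+3n+2}$ for every $j$, and at most $N^{-2}$ for $j=N$. The SCL decoder errs only if some step has at least $L$ rivals, or if step $N$ has a rival. By Markov's inequality and \eqref{eq:param}, its error probability averaged over $\gamma$ is at most
\[
\frac4N+\frac{N^2\,2^{T+3n+2}}L+\frac1{N^2}\le\frac6N .
\]
Some choice of $\gamma$ does at least as well as the average, which completes the proof.
\end{proof}

\begin{remark}[Agreement with the usual definition]\label{rmk:def}
Let $\pe<1/2$. Consider the Ar\i kan code of highest rate that has error probability at most $\pe$ under SC decoding, or that has $\sum_{i\notin F}Z_i\le\pe$. Its gap is at least $\Delta_1(N)$, and for large $n$ it is at most the gap of the code in \eqref{eq:sc}. By Theorem~\ref{th:main} with $L=1$, all these gaps lie between $c\,\Phi(n)/N$ and $Cn^2\Phi(n)/N$. Hence they define the same exponent, and $W$ has scaling exponent $\mu$ if and only if $\Phi(n)=N^{1-1/\mu+o(1)}$.
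\end{remark}

\section{Consequences for the Scaling Exponent}\label{sec:exp}

\subsection{Precoded Polar Codes}

The numerical exponents below rest on two published results. Let $\mu_-=3.579$, and let $\mu_+=4.714$ in general and $\mu_+=3.639$ for the BEC.
\begin{itemize}
\item If the error probabilities of the unfrozen synthetic channels sum to at most a fixed small constant, then $I(W)-R\ge cN^{-1/\mu_-}$ \cite{HAU14}.
\item The fraction of nodes at depth $d$ with $\rho(W_v)\ge2^{-2d}$ is $O(2^{-d/\mu_+})$; see \cite[Lemma 1]{MHCG21} and \cite[Theorem 2]{MHU16}.
\end{itemize}

\begin{corollary}[Scaling exponent of SCL decoding]\label{cor}
Let $\pe<1/2$, let $n$ be large, and let $K=\log(2L)\le\sqrt N$.
\begin{enumerate}
\item A list reduces the gap by a factor of at most $Cn^2K$:
\[
\frac{\Delta_1(N)}{Cn^2K}\le\Delta_L(N)\le\Delta_1(N).
\]
\item If $W$ has scaling exponent $\mu$, then $\Delta_L(N)=N^{-1/\mu+o(1)}K^{2/\mu-1}$, uniformly in $L$.
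\item Without any such assumption,
\[
c\,n^{-2}N^{-1/\mu_-}K^{2/\mu_--1}\le\Delta_L(N)\le C\,n^4N^{-1/\mu_+}K^{2/\mu_+-1}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Recall that $N/(2K^2)\le2^m\le N/K^2$. The first claim follows from Theorem~\ref{th:main}, \eqref{eq:sc}, and $\Phi(n)\le2K^2\Phi(m)$. For the second, insert $\Phi(m)=2^{m(1-1/\mu)+o(n)}$ in \eqref{eq:main}.

For the third, apply the first published result to the code in \eqref{eq:sc} of length $2^m$. Together with $\Phi(m)\ge c$, this gives $\Phi(m)\ge c\,(m+1)^{-2}2^{m(1-1/\mu_-)}$. The second published result and the bound $H(1-H)\le2\rho$ give $\Phi(m)\le C2^{m(1-1/\mu_+)}$. Insert both bounds in \eqref{eq:main}.
\end{proof}

Thus, for $L=2^{N^{\beta+o(1)}}$ with $0\le\beta<1/2$, the best scaling exponent under SCL decoding is
\[
\frac{\mu}{1+\beta(\mu-2)} .
\]
For $\beta=0$ it equals $\mu$ and is attained by Ar\i kan codes, which answers the question of \cite{MHU15}. By the third claim, no linear code has a scaling exponent below $3.579$ under SCL decoding with a polynomial list, on any BMS channel.

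\subsection{Polar Codes without Precoding}

The gain for $\beta>0$ comes from choosing the frozen set and the precoder for the list decoder. The next result shows that enlarging the list alone is not enough.

\begin{theorem}[Ar\i kan codes under any decoder]\label{th:map}
There are constants $p_0,c,n_0>0$, depending only on $W$, with the following property. If $n\ge n_0$ and an Ar\i kan code has error probability at most $p_0$ under some decoder, then $I(W)-R\ge c\,\Phi(n)/N$.
\end{theorem}

\begin{proof}
The claim is trivial if $R=0$. Otherwise, let $z=\max_{i\notin F}Z_i$, and let $j$ be the last frozen position, with $j=0$ if $F$ is empty. We first show that $z$ is small.

Suppose that $j<N$. All positions after $j$ carry uniform message bits. So, even with $U^j$ revealed, estimating $U_{j+1}$ is the decision problem of the synthetic channel $j+1$. A channel with bit error probability $q$ has $Z\le2\sqrt q$, and hence $Z_{j+1}^2\le4p_0$. As $Z_1\ge Z(W)$, the case $j=0$ is excluded when $p_0$ is small.

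If $0<j<N$, then the leaves $j$ and $j+1$ are the words $v01\cdots1$ and $v10\cdots0$ for some node $v$. By \eqref{eq:Z}, $Z_j\le2Z(W_v)$ and $Z_{j+1}\ge Z(W_v)^2$. Hence $z\le Z_j\le2\sqrt{Z_{j+1}}\le(64p_0)^{1/4}$. If $j=N$, then $z\le Z_N=Z(W)^N$. So $z$ can be made smaller than any fixed constant by choosing $p_0$ and $n_0$.

Once $z<\delta$, every leaf with $\rho\ge\delta$ is frozen, and it has $1-h_i\ge\delta$. Parts 1 and 2 of Lemma~\ref{lem:count} give
\[
N\bigl(I(W)-R\bigr)=\sum_{i\in F}(1-h_i)-\sum_{i\notin F}h_i\ge c\,\delta\,\Phi(n)-C\,\Phi(n)\sup_{0<x\le z}x\log^2(1/x).
\]
For small $z$, the second term is at most half of the first.
\end{proof}

By Remark~\ref{rmk:def}, for $\pe\le p_0$ the scaling exponent of Ar\i kan codes is therefore the same under MAP decoding as under SC decoding.

\section{Conclusions}\label{sec:concl}

This paper determines the gap to capacity of polar codes under list decoding, for the best frozen set and precoder, up to a polylogarithmic factor. The gap amounts to about $\log L$ bits for each un-polarized node with $(\log L)^2$ leaves. As a result, a list of size $2^{N^{o(1)}}$ does not change the scaling exponent, while larger lists improve it according to \eqref{eq:law}.

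Several questions remain. The bounds in Theorem~\ref{th:main} differ by a factor $O(\log^4N)$, so they do not predict the gains observed at short lengths. The value of $\mu$ itself, and its existence for a general BMS channel, are not settled here. Theorem~\ref{th:map} is proved only for small error probabilities. Finally, the converse does not cover decoders that use future frozen values to rank paths, or that combine several decoding orders. Whether such decoders can improve the exponent in polynomial time is open.

\appendices

\section{Proof of Intermediate Lemmas}\label{app:proofs}

We first collect some estimates for a single BMS channel $V$, dropping the argument $V$. By \eqref{eq:HZ},
\begin{equation}\label{eq:Hrho}
\rho^2/2\le H(1-H)\le2\rho .
\end{equation}
We also claim that, for an absolute constant $C$ and some $c_\delta>0$,
\begin{equation}\label{eq:sigma}
\sigma^2\le C\rho,\qquad\text{and}\qquad \sigma\ge c_\delta\ \text{ whenever }\rho\ge\delta>0 .
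\end{equation}
To see this, define
\[
G(p,s)=p(\log p+s)^2+(1-p)(\log(1-p)+s)^2 ,
\]
extended by continuity to $[0,1]^2$. Then $\EE(\imath_V-s)^2=\EE\,G(p,s)$.

We have $G(p,0)\le C\sqrt{p(1-p)}$, so $\sigma^2\le CZ$. We also have $G(p,1)\le C(1-2p)^2$, and $\EE(1-2p)^2\le1-Z^2$ by Jensen's inequality. So $\sigma^2\le2C(1-Z)$, and the first part of \eqref{eq:sigma} follows.

The function $G$ vanishes only at $(0,0)$, $(1,0)$, and $(1/2,1)$. If $\rho\ge\delta$, then $H\in[\delta^2,1-\delta]$. Hence $\sigma^2=\EE\,G(p,H)$ is at least the minimum of $G$ on $[0,1]\times[\delta^2,1-\delta]$, which is positive.

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $\phi(V)=(\log(1/\rho(V)))^{-2}\in[0,1]$. With sums over the nodes at depth $d$, put
\[
\Psi(d)=\sum_v\phi(W_v),\qquad \Sigma(d)=\sum_v\sigma(W_v).
\]
We show that $\Sigma$ grows quickly, and that $\Psi$ cannot outgrow it.

By the chain rule, the sum of $\imath_{V^0}$ and $\imath_{V^1}$, taken on a common probability space, equals the sum of two independent copies of $\imath_V$. This identity also underlies \cite{Ari16}. The triangle inequality for standard deviations gives $\sigma(V^0)+\sigma(V^1)\ge\sqrt2\,\sigma(V)$, and thus
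\begin{equation}\label{eq:Sigma}
\Sigma(d+1)\ge\sqrt2\,\Sigma(d).
\end{equation}

Next, suppose that $\rho(V)=2^{-x}$ with $x\ge20$. Then one child of $V$ has $\rho\le2^{1-x}$ and the other has $\rho\le2^{2-2x}$. For small $Z$ this is immediate from \eqref{eq:Z}. For large $Z$ it follows from $1-Z(V^1)\le2(1-Z)$ and $1-Z(V^0)\le1-Z(V^0)^2\le(1-Z^2)^2$. Therefore,
\[
\phi(V^0)+\phi(V^1)\le\frac{5}{4(x-1)^2}\le1.4\,\phi(V).
\]
If instead $\rho(V)>2^{-20}$, then $\phi(V^0)+\phi(V^1)\le2\le C\sigma(V)$ by \eqref{eq:sigma}. Summing over the nodes gives $\Psi(d+1)\le1.4\,\Psi(d)+C\,\Sigma(d)$. With \eqref{eq:Sigma},
\[
\frac{\Psi(d+1)}{\Sigma(d+1)}\le\frac{1.4}{\sqrt2}\cdot\frac{\Psi(d)}{\Sigma(d)}+C .
\]
Since $1.4<\sqrt2$ and $\Sigma(0)=\sigma(W)>0$, there is a constant $C_3$ with $\Psi(d)\le C_3\Sigma(d)$ for all $d$.

By \eqref{eq:sigma}, we can choose $\delta>0$ such that $\sigma(V)\le\phi(V)/(2C_3)$ whenever $\rho(V)<\delta$. Let $A(d)$ be the number of nodes at depth $d$ with $\rho\ge\delta$. The other nodes contribute at most $\Sigma(d)/2$ to $\Sigma(d)$. As $\sigma$ is bounded, it follows that $\Sigma(d)\le CA(d)$. Moreover, \eqref{eq:Hrho} gives $A(d)\le2\Phi(d)/\delta^2$ and $\Phi(d)\le C\Psi(d)$.

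Hence $\Psi$, $\Sigma$, $A$, and $\Phi$ are within constant factors of one another. This proves parts 1 and 2, and with \eqref{eq:Sigma} it gives $\Phi(d)\ge c$. The bound $\Phi(d+1)\le2\Phi(d)$ follows from \eqref{eq:HZ} and the concavity of $x(1-x)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:fluct}]
For every channel $V$, we have $\imath_V\ge0$ and $\EE\,2^{\imath_V/2}=\EE[\sqrt p+\sqrt{1-p}]\le\sqrt2$. So $\imath_V$ is sub-exponential with an absolute constant, and its third moment is uniformly bounded. Part 1 now follows from \eqref{eq:iid}, \eqref{eq:sigma}, and the Berry--Esseen theorem.

For part 2, \eqref{eq:iid} and Bernstein's inequality for sub-exponential variables give an absolute constant $C$ such that every node $v$ satisfies
\[
\PP\Bigl(\imath(J_v)>h(J_v)+C\bigl(\sqrt{|J_v|\,n}+n\bigr)\Bigr)\le N^{-2}.
\]
The tree has fewer than $2N$ nodes, so with probability at least $1-2/N$ none of these events occurs. An interval $J$ is a disjoint union of intervals $J_v$, with at most two of each size. The sizes are powers of two not exceeding $|J|$. Summing the bounds over this union proves the claim.
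\end{proof}

\end{document}
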